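\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\A{{\mathcal A}}
\def\Kb{{\overline K}}
\def\al{\alpha}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\om{\omega}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\ra{\rightarrow}
\def\e{\mathbf{e}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\Gal{\mathrm{Gal}}
\def\Irr{\mathrm{Irr}}
\def\Br{\mathrm{Br}}
\def\inv{\mathrm{inv}}
\def\res{\mathrm{res}}
\def\cores{\mathrm{cor}}

\title[An arithmetic Frobenius--Schur formula]{An arithmetic Frobenius--Schur formula: the number of Galois extensions of a $p$-adic field}
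\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the Galois extensions of a $p$-adic field $K$ with a prescribed Galois group, for every finite group and every prime $p$. The number of homomorphisms from the absolute Galois group of $K$ to a solvable group is shown to be a sum over its $K$-valued irreducible characters, in which the Hasse invariant plays the part of the Frobenius--Schur indicator. This extends the formulas of Shafarevich and Yamagishi for $p$-groups to all groups that can occur as Galois groups over $K$. The same formula gives the exact number of solutions of any finite embedding problem over $K$ with solvable kernel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite extension $K$ of $\Q_p$ has only finitely many extensions of each degree, and counting them is a classical problem of local arithmetic. Answers have been of three kinds: (a) counts of all extensions of a given degree, due to Krasner \cite{Kr} and Serre \cite{Se}, (b) counts of Galois extensions whose group is a given $p$-group, due to Shafarevich \cite{Sh} when $\mu_p\not\subset K$ and to Yamagishi \cite{Ya} in general, and (c) counts for particular groups, such as $A_4$ and $S_4$ in \cite{WJ}. For a given field and group one can also enumerate homomorphisms by machine, as Roe \cite{Ro} does, once a presentation of the absolute Galois group $\Ga_K$ is available. Presentations were found by Jannsen and Wingberg \cite{JW} for odd $p$ and by Diekert \cite{Di} for a class of dyadic fields, and one was recently announced for $\Q_2$ by Roe and Turturean \cite{RT}. To our knowledge there has been no formula for a general group.

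In this paper we prove such a formula. It is uniform in $p$, and neither its statement nor its proof involves a presentation of $\Ga_K$. Its model is the theorem of Frobenius and Schur \cite{FS} for a closed surface $S$ with $k$ crosscaps,
\begin{equation}\label{FS}
|\Hom(\pi_1S,G)|=|G|\sum_{\chi=\overline\chi}\nu(\chi)^k\Big(\frac{|G|}{\chi(1)}\Big)^{k-2}.
\end{equation}
Here only the real-valued irreducible characters contribute, and the indicator $\nu(\chi)=\pm1$ is the Brauer class of the corresponding factor of the real group algebra. We show that $\Ga_K$ obeys the same rule, with $K$ in place of the real numbers.

\medskip
In \S\ref{S.inv} we attach two numbers to an extension $E$ of $\Ga_K$ by a finite group $N$ and a class $\al\in H^2(E,\Kb^*)$. The first, $Z(E,\al)$, counts the sections of $E$, each weighted by the Hasse invariant of the pullback of $\al$. The second, $W(E,\al)$, is a sum over the Galois-fixed projective representations of $N$. For surface groups the corresponding numbers are equal by a theorem of Turaev \cite{Tu}; a field-theoretic approach to Yamagishi's formula is developed in \cite{BG}. We are mainly interested in the case $\al=1$, but the general one is needed for the induction. In \S\ref{S.split} we use Clifford theory to show that $Z$ and $W$ decompose in the same way along a normal subgroup. For solvable $N$ this reduces the equality $Z=W$ to the case when $N$ is an irreducible Galois module.

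\smallskip
Such a module is either isotropic or symplectic for the commutator pairing of $\al$. In \S\ref{S.abelian} we see that in the first case the equality follows from Tate's local theorems, while in the second it says that a Gauss sum over $H^1(K,N)$ is \emph{positive}. The quadratic function in this sum is the one studied by Zarhin \cite{Za} and by Poonen and Rains \cite{PR}; over $\Q_2$, Gauss sums of this kind also enter \cite{RT}. We determine the sign by local arguments in \S\ref{S.signs}, except for ramified modules of order a power of $2$ over dyadic fields. That case is treated in \S\ref{S.solve} by global reciprocity.

\smallskip
To state the results, let $d=[K:\Q_p]$, write $m_p$ for the $p$-part of $m$, and put
$$
\e(B)=\exp(2\pi i\,\inv_K B),\qquad B\in \Br (K).
$$
Let $\Irr_K(G)$ be the set of irreducible characters of $G$ over $\Kb$ whose values lie in $K$. Each $\chi\in\Irr_K(G)$ corresponds to a simple factor $B_\chi$ of the group algebra $KG$ with center $K$, and we call $\ep_K(\chi)=\e(B_\chi)$ its \textsf{indicator}.

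\begin{theorem}[Counting formula]\label{Main}
Let $K$ be an extension of $\Q_p$ of degree $d$ and $G$ a finite solvable group. Then
\begin{equation}\label{hom}
|\Hom(\Ga_K,G)|=|G|\sum_{\chi\in\Irr_K(G)}\ep_K(\chi)\Big(\frac{|G|}{\chi(1)}\Big)_p^{d}.
\end{equation}
Consequently the number of Galois extensions of $K$ in $\Kb$ with group isomorphic to $G$ is
\begin{equation}\label{ext}
\frac1{|\Aut\, G|}\sum_{H\le G}\mu(H,G)\,|H|\sum_{\chi\in\Irr_K(H)}\ep_K(\chi)\Big(\frac{|H|}{\chi(1)}\Big)_p^{d},
\end{equation}
where $\mu$ is the M\"obius function of the lattice of subgroups.
\end{theorem}

All finite quotients of $\Ga_K$ are solvable, so this determines the number of $G$-extensions for every finite group $G$. We do not claim \eqref{hom} itself for non-solvable groups; see Remark~\ref{R.McKay}.

Theorem~\ref{Main} is the case $L=K$ of a result on embedding problems. Let $L/K$ be a finite Galois extension and $G\ra\Gal(L/K)$ a surjection of finite groups with kernel $N$. A \textsf{solution} is a homomorphism $\Ga_K\ra G$, not necessarily onto, which lifts $\Ga_K\ra \Gal(L/K)$. For abelian $N$, Demushkin and Shafarevich \cite{DS} proved that the existence of a solution can be read off from the skew group algebra $L\rtimes G$; see \cite{ILF} for this theory and for results on non-abelian kernels. We show that the same algebra determines the number of solutions whenever $N$ is solvable.

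\begin{theorem}[Embedding problems]\label{MainEmb}
If $N$ is solvable, then the number of solutions is
\begin{equation}\label{emb}
|N|\sum_B\e(B)\Big(\frac{|G|}{\deg B}\Big)_p^{d}.
\end{equation}
Here $B$ runs over the simple factors of $L\rtimes G$ with center $K$, and $\deg B=\sqrt{\dim_KB}$.
\end{theorem}

Both theorems are deduced in \S\ref{S.count}, which also contains examples and an application to the isomorphism type of $\Ga_K$.

\section{Local counting invariants}\label{S.inv}

\subsection{Notation} Unless stated otherwise, $K$ is an extension of $\Q_p$ of degree $d$ and $\Ga=\Ga_K$. Homomorphisms and cochains are continuous, and $2$-cocycles are normalized. We identify $H^2(\Ga,\Kb^*)$ with $\Br (K)$ by crossed products and write it additively. For a finite $\Ga$-module $N$, let $N'=\Hom(N,\Kb^*)$ and $h^i=|H^i(K,N)|$. We use the two local theorems of Tate \cite[I.2.3, I.2.8]{Mi}: the cup product
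\begin{equation}\label{Tate}
H^i(K,N)\times H^{2-i}(K,N')\longrightarrow \Br (K)=\Q/\Z
\end{equation}
is a perfect pairing, and
\begin{equation}\label{Euler}
h^1=h^0\,h^2\,|N|_p^d.
\end{equation}

\subsection{Weighted counts of sections} A \textsf{pair} $(E,\al)$ over $K$ consists of an extension of profinite groups
$$
1\longrightarrow N\longrightarrow E\overset{\pi}\longrightarrow\Ga\longrightarrow1
$$
with finite \textsf{kernel} $N$, together with a cocycle $\al\in Z^2(E,\Kb^*)$; here $E$ acts on $\Kb$ through $\pi$. A \textsf{section} is a homomorphism $s:\Ga\ra E$ with $\pi s=\mathrm{id}$. There are finitely many, because $K$ has finitely many extensions of each degree. The class $s^*\al\in \Br (K)$ depends only on the $N$-conjugacy class of $s$. Define
\begin{equation}\label{def.Z}
Z(E,\al)=\frac1{|N|}\sum_s\e(s^*\al).
\end{equation}

\subsection{Semilinear representations} Consider the ring $\bigoplus_{x\in E}\Kb u_x$ with
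$$
u_x\lambda=x(\lambda)u_x\quad\mbox{and}\quad u_xu_y=\al(x,y)u_{xy}.
$$
An \textsf{$\al$-representation} of a closed subgroup $H\subset E$ is a module over $\bigoplus_{x\in H}\Kb u_x$, finite dimensional over $\Kb$, such that $x\mapsto u_xv$ is locally constant for every vector $v$. Tensor products over $\Kb$ multiply the cocycles. For $A\subset N$ these are the usual projective representations, i.e.\ the modules over the semisimple algebra $\Kb^\al A=\bigoplus_{a\in A}\Kb u_a$. We denote the set of irreducible ones by $\Irr_\al(A)$, and write $V_\psi$ for the space of $\psi\in\Irr_\al(A)$ and $\psi(1)$ for its dimension.

Assume that $A\subset N$ is normal in $E$. Conjugation by $u_x$ permutes the simple factors of $\Kb^\al A$, so $E$ acts on $\Irr_\al(A)$. The stabilizer $E_\psi$ of $\psi$ is open and contains $A$. The following is the semilinear form of the usual Clifford obstruction.

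\begin{lemma}\label{L.Clifford}
There is a unique class $\al_\psi\in H^2(E_\psi/A,\Kb^*)$ with the following property: for a cocycle $\beta$ on $E_\psi/A$, the module $V_\psi$ extends to an $\al\beta^{-1}$-representation of $E_\psi$ if and only if $\beta$ represents $\al_\psi$.
\end{lemma}
\begin{proof}
By the Skolem--Noether theorem, for every $x\in E_\psi$ there is an $x$-semilinear bijection $T_x$ of $V_\psi$, unique up to a scalar, such that $T_xu_aT_x^{-1}$ acts as $u_xu_au_x^{-1}$ for all $a\in A$. On a small open subgroup we may take the coordinatewise Galois action in some basis. By choosing the $T_x$ first on coset representatives, we can therefore arrange that $x\mapsto T_xv$ is locally constant, $T_1=1$, and $u_aT_x=\al(a,x)T_{ax}$ for $a\in A$. Define $\beta$ by
$$
T_xT_y=\al(x,y)\beta(x,y)^{-1}T_{xy}.
$$
Then $\beta$ is a cocycle which depends only on the cosets of $x$ and $y$ modulo $A$. Every extension as in the statement is of this form. Two choices of $T$ differ by a function $E_\psi/A\ra\Kb^*$, which changes $\beta$ by its coboundary.
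\end{proof}

We also write $\al_\psi$ for a cocycle in this class. When $A=N$, the action on $\Irr_\al(N)$ factors through $\Ga$, and the class of a fixed element lies in $\Br (K)$.

\begin{defn}
The \textsf{Brauer class} of $\chi\in\Irr_\al(N)^\Ga$ is $b(\chi)=\al_\chi$. The \textsf{character sum} of the pair is
\begin{equation}\label{def.W}
W(E,\al)=\sum_{\chi\in\Irr_\al(N)^\Ga}\e(b(\chi))\Big(\frac{|N|}{\chi(1)}\Big)_p^d.
\end{equation}
\end{defn}

Both $Z$ and $W$ depend only on the cohomology class of $\al$. Replacing $\al$ by $\al\cdot\pi^*\beta$, where $\beta$ is a cocycle on $\Ga$, multiplies both of them by $\e(\beta)$. In particular they agree when $N$ is trivial.

\section{Splitting along a normal subgroup}\label{S.split}

Fix a pair $(E,\al)$ and a subgroup $A\subset N$ which is normal in $E$. They determine two families of smaller pairs. First, if $t$ is a section of $E/A$, the preimage $E_t\subset E$ of $t(\Ga)$ gives a pair $(E_t,\al)$ with kernel $A$. Second, let
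$$
\Psi=\{\psi\in\Irr_\al(A)\;|\;\pi(E_\psi)=\Ga\}\quad\mbox{and}\quad N_\psi=N\cap E_\psi.
$$
Each $\psi\in\Psi$ gives a pair $(E_\psi/A,\al_\psi)$ with kernel $N_\psi/A$. We assign to it the weight
$$
c_\psi=\frac{|N_\psi|}{|N|}\Big(\frac{|A|}{\psi(1)}\Big)_p^d.
$$

\begin{lemma}\label{L.splitW}
We have $W(E,\al)=\sum_{\psi\in\Psi}c_\psi\,W(E_\psi/A,\al_\psi)$.
\end{lemma}
\begin{proof}
The restriction to $A$ of $\chi\in\Irr_\al(N)$ involves a single $N$-orbit of elements $\psi$, of size $|N|/|N_\psi|$. If $\chi$ is fixed by $\Ga$, this orbit is stable under $E$; this means that $E=NE_\psi$, i.e.\ $\psi\in\Psi$.

Fix $\psi\in\Psi$ and extend $V_\psi$ to an $\al\al_\psi^{-1}$-representation of $E_\psi$. By Clifford's theorem, the $\chi$ lying over $\psi$ correspond bijectively to the $\chi'\in\Irr_{\al_\psi}(N_\psi/A)$ via
$$
V_\chi=\mathrm{Ind}_{N_\psi}^N(V_\psi\otimes V_{\chi'}),\quad\mbox{and so}\quad \frac{|N|}{\chi(1)}=\frac{|A|}{\psi(1)}\cdot\frac{|N_\psi/A|}{\chi'(1)}.
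$$
The bijection commutes with $E_\psi$, so $\chi$ is fixed by $\Ga$ exactly when $\chi'$ is. In that case let $\beta$ represent $b(\chi')$ and extend $V_{\chi'}$ to an $\al_\psi\beta^{-1}$-representation of $E_\psi/A$. Since $E=NE_\psi$, inducing $V_\psi\otimes V_{\chi'}$ from $E_\psi$ to $E$ gives an $\al\beta^{-1}$-representation that extends $V_\chi$. Thus $b(\chi)=b(\chi')$, and the formula follows.
\end{proof}

\begin{lemma}\label{L.splitZ}
Assume that $Z=W$ for all the pairs $(E_t,\al)$. Then
$$
Z(E,\al)=\sum_{\psi\in\Psi}c_\psi\,Z(E_\psi/A,\al_\psi).
$$
\end{lemma}
\begin{proof}
The sections of $E$ that lift $t$ are the sections of $E_t$. An element $\psi\in\Irr_\al(A)$ is fixed by $E_t$ exactly when $t(\Ga)\subset E_\psi/A$, which forces $\psi\in\Psi$. Its Brauer class for the pair $(E_t,\al)$ is then $t^*\al_\psi$, by Lemma~\ref{L.Clifford}. Therefore
$$
Z(E,\al)=\frac{|A|}{|N|}\sum_tW(E_t,\al)=\frac{|A|}{|N|}\sum_{\psi\in\Psi}\Big(\frac{|A|}{\psi(1)}\Big)_p^d\sum_{t(\Ga)\subset E_\psi/A}\e(t^*\al_\psi).
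$$
The inner sum equals $|N_\psi/A|\,Z(E_\psi/A,\al_\psi)$.
\end{proof}

Call a pair \textsf{irreducible} if its kernel is an irreducible $\F_\ell[\Ga]$-module for some prime $\ell$.

\begin{cor}\label{C.reduce}
Let $\mathcal P$ be a class of pairs over $K$ with solvable kernels, closed under the passage to the pairs $(E_t,\al)$ and $(E_\psi/A,\al_\psi)$. If $Z=W$ for the irreducible pairs in $\mathcal P$, then $Z=W$ for all pairs in $\mathcal P$.
\end{cor}
\begin{proof}
We use induction on $|N|$. If $N\neq 1$ and the pair is not irreducible, then $E$ has a normal subgroup $1\ne A\subsetneq N$, because a finite solvable minimal normal subgroup is elementary abelian. The pairs in Lemmas~\ref{L.splitW} and \ref{L.splitZ} then have smaller kernels.
\end{proof}

\section{The abelian theory}\label{S.abelian}

Throughout this section $N$ is abelian, and thus a $\Ga$-module, which we write additively. The group $\widetilde N=\bigcup_{a\in N}\Kb^*u_a$ is a central extension of $N$ by $\Kb^*$. Its commutator
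$$
\om(a,b)=u_au_bu_a^{-1}u_b^{-1}
$$
is an alternating $\Ga$-equivariant pairing on $N$. For an irreducible pair, $\om$ is either trivial or nondegenerate. We settle the first case and restate the second in terms of a Gauss sum.

\subsection{The quadratic function} Suppose that $E$ has a section $s_0$. The other sections are the products $\xi s_0$ with $\xi\in Z^1(\Ga,N)$, and their conjugacy classes are indexed by $H^1(K,N)$. Setting $q(\xi)=(\xi s_0)^*\al$, we have
\begin{equation}\label{Z=Gauss}
Z(E,\al)=\frac1{h^0}\sum_{\xi\in H^1(K,N)}\e(q(\xi)).
\end{equation}
Conjugation by $u_{s_0(\si)}$ defines an action of $\Ga$ on $\widetilde N$. Let $\delta:H^1(K,N)\ra\Br (K)$ be the connecting map of the central extension $\widetilde N$. The next lemma is due to Zarhin \cite{Za}; see also \cite[\S2]{PR}.

\begin{lemma}\label{L.quad}
We have $q(\xi)-q(0)=\delta(\xi)$ and, with the cup product taken using $\om$,
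\begin{equation}\label{quad}
q(\xi+\eta)-q(\xi)-q(\eta)+q(0)=\eta\cup\xi.
\end{equation}
\end{lemma}
\begin{proof}
Computing $q(\xi)$ with the lifts $u_{\xi_\si}u_{s_0(\si)}$ gives the cocycle $s_0^*\al$ multiplied by $u_{\xi_\si}\cdot\si(u_{\xi_\tau})\cdot u_{\xi_{\si\tau}}^{-1}$, and the latter represents $\delta(\xi)$. If $s_0$ is replaced by $\eta s_0$, this expression is multiplied by $\om(\eta_\si,\si\xi_\tau)$, which gives \eqref{quad}.
\end{proof}

\begin{prop}\label{P.isotropic}
If $\om$ is trivial, then $Z(E,\al)=W(E,\al)$.
\end{prop}
\begin{proof}
Here $\widetilde N$ is abelian. The elements of $\Irr_\al(N)$ have degree one and correspond to the splittings of $\widetilde N\ra N$, so they form a torsor under $N'$.

{\sc Case 1}. Assume that $\Ga$ fixes some $\chi_0$. By Lemma~\ref{L.Clifford}, there is a cocycle $\beta$ on $\Ga$ for which $E$ has a one-dimensional $\al\beta^{-1}$-representation. Then $\al$ is cohomologous to $\pi^*\beta$, so we may assume that $\al=1$. The fixed $\chi$ are now the elements of $H^0(K,N')$, and $b(\chi)=\chi\cup c$, where $c\in H^2(K,N)$ is the class of $E$. If $c\ne0$, then $W=0$ by \eqref{Tate} and there are no sections. If $c=0$, then $W=h^2|N|_p^d$ and $Z=h^1/h^0$, and these are equal by \eqref{Euler}.

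{\sc Case 2}. Assume that $\Ga$ has no fixed point, so that $W=0$. We may suppose that a section $s_0$ exists. Choose a splitting $j:N\ra\widetilde N$ and define $x_\si\in N'$ by $\si(j(a))=x_\si(\si a)\,j(\si a)$. The class $x\in H^1(K,N')$ is nonzero, since no splitting is equivariant. Computing $\delta$ with $j$ gives $\delta(\xi)=x\cup\xi$. Hence \eqref{Z=Gauss} vanishes by \eqref{Tate}.
\end{proof}

\subsection{Symplectic modules}\label{S.symp} Assume next that $\om$ is nondegenerate; we then call $(N,\om)$ a \textsf{symplectic module}. In this case $|N|=n^2$ and
$$
\A=\Kb^\al N\cong M_n(\Kb),
$$
so $\Irr_\al(N)$ has a single element $\chi$. Up to isomorphism, the $N$-graded algebra $\A$ depends only on $\om$. Its graded automorphisms are given by the characters of $N$, i.e.\ they are the conjugations by the $u_a$. It follows that conjugation identifies $E$ with the group of all ring automorphisms of $\A$ which, for some $\si\in\Ga$, are $\si$-semilinear and send each line $\Kb u_a$ to $\Kb u_{\si a}$. Conversely, for any symplectic module this group is an extension of $\Ga$ by $N$. Together with the multiplier of its projective action on $\Kb^n$ it forms a pair with commutator $\om$.

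A section $s$ is thus a semilinear action of $\Ga$ on $\A$, and the fixed ring $\A^s$ is a central simple $K$-algebra of degree $n$. By the proof of Lemma~\ref{L.Clifford}, the class
$$
[s]=s^*\al-b(\chi)
$$
is the multiplier of any family of semilinear operators on $\Kb^n$ inducing $s$. Up to sign it is the Brauer class of $\A^s$. In particular it is killed by $n$, and by the rank of any idempotent matrix lying in $\A^s$. Define the \textsf{Gauss sum}
\begin{equation}\label{def.g}
g_K(N)=\sum_s\e([s]),
\end{equation}
where $s$ runs over the $N$-conjugacy classes of sections. It depends only on $(N,\om)$.

\begin{lemma}\label{L.positive}
If $\om$ is nondegenerate, then $Z(E,\al)=W(E,\al)$ if and only if $g_K(N)$ is a positive real number. If $E$ has a section, then $|g_K(N)|=\sqrt{h^1}$.
\end{lemma}
\begin{proof}
Since $N\cong N'$, we have $h^2=h^0$ and $\sqrt{h^1}=h^0n_p^d$. Therefore
$$
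Z=\e(b(\chi))\,g_K(N)/h^0\quad\mbox{and}\quad W=\e(b(\chi))\sqrt{h^1}/h^0.
$$
If there is no section, then $g_K(N)=0$. Otherwise \eqref{quad} and \eqref{Tate} give
$$
|g_K(N)|^2=\sum_{\eta}\e\big(q(\eta)-q(0)\big)\sum_\xi\e(\eta\cup\xi)=h^1.
$$
Both statements follow.
\end{proof}

We will use the following standard criterion.

\begin{lemma}\label{L.Lagr}
Let $H$ be a finite abelian group with a perfect symmetric pairing $\cup$ to $\Q/\Z$, and let $q:H\ra\Q/\Z$ satisfy \eqref{quad}. If $q$ vanishes on a subgroup $\La$ with $\La^\perp=\La$, then $\sum_{\xi\in H}\exp(2\pi iq(\xi))=|\La|$.
\end{lemma}
\begin{proof}
For $\eta\in\La$ we have $q(\xi+\eta)=q(\xi)+\eta\cup\xi$. Hence the sum over any coset other than $\La$ is zero.
\end{proof}

\section{Signs of the Gauss sums}\label{S.signs}

The main results of this section are Propositions~\ref{P.odd} and \ref{P.two}, which show that $g_K(N)>0$ for most irreducible symplectic modules $N$ over $\F_\ell$. Such a module has dimension at least $2$, so $h^0=h^2=1$. If $\ell\ne p$, then also $h^1=1$. There is then only one class of sections, and the assertion is that its algebra splits. If $\ell=p$, then $h^1=n^{2d}$, and wild inertia acts trivially on $N$ because it is a normal pro-$p$ subgroup of $\Ga$.

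\subsection{Modules of odd order}

\begin{prop}\label{P.odd}
If $N$ is an irreducible symplectic module over $\F_\ell$ and $\ell$ is odd, then $g_K(N)>0$.
\end{prop}
\begin{proof}
Rescale the basis of $\A$ so that $u_au_b=\om(a,b)^{1/2}u_{a+b}$, with the square root taken in $\mu_\ell$. Then
$$
s_0(\si)(\lambda u_a)=\si(\lambda)u_{\si a}
$$
defines a section. It fixes the element $J=\frac1n\sum_au_a$, which has square $1$ and matrix trace $1$. So $\A^{s_0}$ contains idempotents of the coprime ranks $(n\pm1)/2$, and $[s_0]=0$. This proves the proposition when $\ell\ne p$.

Let $\ell=p$. The automorphism $u_a\mapsto u_{-a}$ of $\A$ conjugates $\xi s_0$ into $(-\xi)s_0$, so these sections have the same class. Taking $\eta=-\xi$ in \eqref{quad} gives $2[\xi s_0]=\xi\cup\xi$. As $[\xi s_0]$ has odd order, it vanishes on every isotropic subspace of $H^1(K,N)$. The result now follows from Lemma~\ref{L.Lagr} and Lemma~\ref{L.hyperbolic} below.
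\end{proof}

\begin{lemma}\label{L.hyperbolic}
If $p$ is odd and $N$ is an irreducible symplectic module over $\F_p$, then $H^1(K,N)$ has a subspace $\La$ with $\La^\perp=\La$.
\end{lemma}
\begin{proof}
Let $L$ be the splitting field of $N$ and $Q=\Gal(L/K)$. The extension $L/K$ is tame, and $\mu_p\subset L$ because $\om$ is equivariant. Let $\mathfrak m$ be the maximal ideal of the integers of $L$, let $e_L$ be its absolute ramification index, and put $t=pe_L/(p-1)$. Filter $M=L^*/L^{*p}$ by the images $M^i$ of $1+\mathfrak m^i$. By \cite[Ch.~I, \S\S5--6]{FV}:
\begin{itemize}
\item $M/M^1$ and $M^t$ have order $p$, and $M^{t+1}=0$;
\item for $0<i<t$, the quotient $M^i/M^{i+1}$ is $\mathfrak m^i/\mathfrak m^{i+1}$ if $p\nmid i$ and is zero if $p\mid i$.
\end{itemize}
Moreover $M^t$ is the group of unramified classes in $M=H^1(L,\mu_p)$.

Let $M^+=M^i$, where $i$ is the least integer greater than $t/2$. The orders of the graded pieces are symmetric about $t/2$. Since $p$ is odd and divides $t$, there is no piece at $t/2$ itself, and so $|M^+|^2=|M|$. If $a,b\in\mathfrak m^i$ are nonzero, then $1-ab$ is a $p$-th power, and the Steinberg relation for the Hilbert symbol gives
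$$
1=\Big(\frac{1-b}{1-ab},\,\frac{b(1-a)}{1-ab}\Big)=\big(1-b,\,b(1-a)\big)=(1-b,\,1-a).
$$
Thus $M^+$ is its own annihilator. The same is then true of the $Q$-stable subspace
$$
\La_L=M^+\otimes\Hom(\mu_p,N)\subset H^1(L,N).
$$

We claim that every $Q$-invariant element of $\La_L$ is a norm from $\La_L$. It suffices to check this on the graded pieces. The last piece is the group of unramified classes, which is isomorphic to $N$ and has no nonzero invariants. The others are vector spaces over the residue field of $L$, with semilinear $Q$-action. By tameness this residue field contains an element $\lambda$ with $\sum_{\si\in Q}\si\lambda=1$, and an invariant $x$ is the norm of $\lambda x$. This proves the claim.

Now put $\La=\cores(\La_L)$. By the projection formula, $\La^\perp=\res^{-1}(\La_L)$. Since $\res\circ\cores$ is the norm, $\La\subset\La^\perp$, and by the claim these two spaces have the same image under $\res$. It remains to see that $\res$ is injective. The tame group $Q$ has a normal subgroup $Q'$ of order prime to $p$ and of $p$-power index. It acts nontrivially on $N$, as $N$ is irreducible of dimension at least $2$. Hence $N^{Q'}=0$ and $H^1(Q,N)=0$.
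\end{proof}

\subsection{An integral model for modules of even order}\label{S.model} Let $Q$ be a finite group acting on a symplectic space $(N,\om)$ over $\F_2$, and assume that
\begin{equation}\label{oddC}
Q\mbox{ has a normal subgroup }C\mbox{ of odd order with }N^C=0.
\end{equation}
Then $H^i(Q,N)=0$ for all $i$. The quadratic forms on $N$ with polarization $\om$ are a torsor under $N$, so one of them, $\kappa$, is invariant under $Q$. Let $\A_\Z$ be the ring with $\Z$-basis $u_a$, $a\in N$, in which
$$
u_au_b=\pm u_{a+b},\qquad u_au_b=\om(a,b)u_bu_a,\qquad u_a^2=(-1)^{\kappa(a)}.
$$
A symplectic basis of $N$ writes $\A_\Z$ as a tensor product of quaternion rings $(\pm1,\pm1)$. It follows that $\A_\Z\otimes\Z_p\cong M_n(\Z_p)$ for odd $p$. It also follows that if the sign $\epsilon$ is defined by
\begin{equation}\label{Arf}
\sum_{a\in N}(-1)^{\kappa(a)}=\epsilon\, n,
\end{equation}
then $\A_\Z\otimes\Q$ is split for $\epsilon=1$ and is Brauer equivalent to $(-1,-1)$ for $\epsilon=-1$.

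The ring $\A_\Z$ is presented by the squares and commutators of the $u_a$, with $a$ in a basis of $N$. So every isometry of $\kappa$ lifts to an automorphism of $\A_\Z$ permuting the $\pm u_a$. The lifts of the elements of $Q$ form an extension of $Q$ by $N$, which splits because $H^2(Q,N)=0$. Fix a splitting $\rho:Q\ra\Aut\,\A_\Z$.

Given any field $K$ of characteristic zero and any homomorphism $\Ga_K\ra Q$, we obtain a symplectic module with $\A=\Kb\otimes\A_\Z$. Its sections are
\begin{equation}\label{sections}
(\xi s_0)(\si)=\si\otimes\rho_\xi(\si),\quad\mbox{where}\quad\rho_\xi(\si)=\xi_\si\,\rho(\si),\quad \xi\in Z^1(\Ga_K,N).
\end{equation}
They all commute with the anti-automorphism $u_a\mapsto u_a^{-1}$ of $\A$, and hence $2[\xi s_0]=0$.

When $K$ is $p$-adic with $p$ odd, $\rho_\xi$ is a homomorphism from a finite quotient of $\Ga$ to $PGL_n(\Z_p)$. By \eqref{sections}, $[\xi s_0]$ is represented by the $\Z_p^*$-valued cocycle which obstructs lifting it to $GL_n(\Z_p)$. The units of an unramified extension have trivial cohomology, so
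\begin{equation}\label{unram}
[\xi s_0]=0\quad\mbox{if $p$ is odd and $\rho_\xi$ is unramified.}
\end{equation}

\begin{prop}\label{P.two}
Let $N$ be an irreducible symplectic module over $\F_2$. If $p$ is odd, or if $N$ is unramified, then $g_K(N)>0$.
\end{prop}
\begin{proof}
Let $Q$ be the image of $\Ga$ in $\Aut\, N$. It is nontrivial and solvable. A nontrivial normal subgroup of $Q$ has no nonzero fixed vectors, so it cannot be a $2$-group. Hence every minimal normal subgroup $C$ satisfies \eqref{oddC}. For odd $p$ we must show that $[s_0]=0$. If $N$ is unramified this is \eqref{unram}, which leaves three cases.

\smallskip
{\sc Case 1}. Assume that $p$ is odd and $N$ is ramified but tame. Take for $C$ a subgroup of prime order $r$ of the cyclic inertia subgroup of $Q$. Then $\Ga$ acts on $C$ by the cyclotomic character modulo $r$. As $r$ is prime to $n$, there is a unique homomorphism $U:C\ra SL_n(\Kb)\subset\A^*$ such that $\rho(c)$ is conjugation by $U_c$. By uniqueness, $s_0(\si)(U_c)=U_{\si c\si^{-1}}$. Therefore, for each character $\theta$ of $C$, the idempotent
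$$
\frac1r\sum_{c\in C}\theta(c)^{-1}U_c
$$
lies in $\A^{s_0}$. Let $m_\theta$ be its rank. Since $C$ permutes the lines $\Kb u_a$, $a\ne0$, freely, a nontrivial character $\theta_1$ occurs in $\A$ with multiplicity
$$
\sum_\theta m_\theta\, m_{\theta\theta_1}=\frac{n^2-1}r.
$$
This number is odd, so some $m_\theta$ is odd and $[s_0]=0$.

\smallskip
{\sc Case 2}. Assume that $p$ is odd and $N$ is wildly ramified. Take $C$ inside the wild inertia subgroup, so that $C$ is an elementary abelian $p$-group. We show that $\rho$ lifts to a homomorphism $Q\ra GL_n(\Z_p)$. The obstruction in $H^2(Q,\Z_p^*)$ is killed by $n$, and $1+p\Z_p$ is uniquely $2$-divisible. So it is enough to lift the reduction of $\rho$ to $GL_n(\F_p)$. For this we use an argument from the theory of endo-permutation modules, cf.\ \cite{Da}.

We have $N=\bigoplus_jN_j$, where the $N_j$ are the nonzero fixed spaces of subgroups $C_j\subset C$ of index $p$. They are mutually orthogonal and are permuted by $Q$. Accordingly
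$$
\A_\Z\otimes\F_p=\bigotimes_j\End(V_j)=\End(V),\qquad V=\bigotimes_jV_j,
$$
where $\End(V_j)$ is spanned by the $u_a$ with $a\in N_j$. The group $\rho(C_j)$ has odd order and acts on these $u_a$ by signs, so it fixes them. The resulting action of $C/C_j$ on $\End(V_j)$ is induced by a unique subgroup $D_j\subset GL(V_j)$ of order $p$. By uniqueness, $\rho(Q)$ permutes the $D_j$.

Let $\Sigma_j\in\End(V_j)$ be the sum of the elements of $D_j$. The dimension of $V_j^{D_j}/\Sigma_jV_j$ is the number of Jordan blocks of $V_j$ that are not free over $D_j$. Since $D_j$ permutes the lines $\F_pu_a$, $0\ne a\in N_j$, freely, $\End(V_j)$ is the sum of $\F_p$ and a free module. So the stable endomorphism ring of $V_j$ is one-dimensional, and there is exactly one such block. It follows that the image of
$$
\bigcap_jV^{D_j}\longrightarrow V\Big/\sum_j\Sigma_jV
$$
is a line, namely $\bigotimes_j\big(V_j^{D_j}/\Sigma_jV_j\big)$. Every matrix inducing an element of $\rho(Q)$ acts on this line. Rescaling the matrices so that they act on it trivially gives the required lift.

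\smallskip
{\sc Case 3}. Assume that $p=2$ and $N$ is unramified. Then $Q$ is cyclic of odd order; let $C$ be a subgroup of prime order $r$. The algebras $\A^{s_0}$ and $\A_\Z\otimes K$ become isomorphic over an extension of odd degree, and their classes are killed by $2$. Since $\inv_K(-1,-1)=d/2$, we get $\e([s_0])=\epsilon^d$.

As $Q$ is abelian, $C$ acts on $H^1(K,N)$ through the coefficients, freely away from $0$. Conjugation by $\rho(c)$ takes $\xi s_0$ to $(c\xi)s_0$, so the terms $\pm1$ of \eqref{def.g} are constant on the orbits. Hence $g_K(N)\equiv\epsilon^d \pmod r$. The same argument applied to \eqref{Arf} gives $n\equiv\epsilon\pmod r$. But $g_K(N)=\pm n^d$ by Lemma~\ref{L.positive}, and $r$ is odd, so $g_K(N)=n^d$.
\end{proof}

\section{The formula for solvable kernels}\label{S.solve}

In this section we complete the proof that $Z=W$. We first record what the local arguments give.

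\begin{cor}\label{C.partial}
We have $Z(E,\al)=W(E,\al)$ in each of the following situations:
\begin{enumerate}
\item[(i)] $p$ is odd and $N$ is solvable;
\item[(ii)] $p=2$ and $N$ is an unramified $\F_2[\Ga]$-module.
\end{enumerate}
In particular, in these situations $g_K(N)>0$ for every symplectic module $N$, irreducible or not.
\end{cor}
\begin{proof}
Both classes of pairs are closed in the sense of Corollary~\ref{C.reduce}; in (ii) the new kernels are subquotients of the module $N$. Their irreducible members are covered by Proposition~\ref{P.isotropic} and, via Lemma~\ref{L.positive}, by Propositions~\ref{P.odd} and \ref{P.two}. The last statement follows from Lemma~\ref{L.positive}, since every symplectic module comes from a pair.
\end{proof}

For the remaining modules we use a product formula, in the manner of Deligne's treatment of local constants \cite{De}. The point is that a tame module can be globalized without ramification at the other dyadic places.

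\begin{prop}\label{P.dyadic}
If $p=2$ and $N$ is a ramified irreducible symplectic module over $\F_2$, then $g_K(N)>0$.
\end{prop}
\begin{proof}
Let $\varpi$ be a uniformizer of $K$. Since $N$ is tame, it is split by $L=K(\mu_m,\varpi^{1/m})$ for some odd $m$. Here
$$
Q=\Gal(L/K)=\mu_m\rtimes\Delta,\quad\mbox{where}\quad\Delta=\Gal(K(\mu_m)/K)\subset(\Z/m)^*.
$$
The inertia subgroup $C=\mu_m$ acts nontrivially on $N$, so it satisfies \eqref{oddC}.

Choose a dense number field $F\subset K$ which contains $\sqrt{-7}$ and $\Q(\mu_m)^\Delta$. It has no real places, and $K=F_v$ for a dyadic place $v$. By weak approximation there is $z\in F^*$ with $z/\varpi\in K^{*m}$ which is a unit at the other dyadic places. The Galois group of $F(\mu_m,z^{1/m})/F$ has order at most $m|\Delta|$ and contains $Q$ as a decomposition group, so it equals $Q$. In this way $N$ becomes a symplectic module over $F$, unramified at the dyadic places other than $v$. The sections \eqref{sections} and their classes are defined over $F$, and they restrict to the corresponding ones over each completion.

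Let $S$ consist of the infinite places, the dyadic places, and the places that ramify in $F(\mu_m,z^{1/m})$. Let $\Ga_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. On the finite group
$$
H=\bigoplus_{w\in S}H^1(F_w,N)\quad\mbox{define}\quad q\big((\xi_w)\big)=\sum_{w\in S}\inv_w[\xi_ws_0].
$$
This function satisfies \eqref{quad} for the sum of the local cup products. By the Poitou--Tate theorem \cite[I.4.10]{Mi}, the image $\La$ of $H^1(\Ga_S,N)$ in $H$ is its own annihilator. If $\xi$ is a cocycle on $\Ga_S$, then $[\xi s_0]\in\Br (F)$ is trivial at all places outside $S$, by \eqref{unram}. The local invariants of a global class add up to zero, so $q$ vanishes on $\La$. Lemma~\ref{L.Lagr} now gives
$$
\prod_{w\in S,\; w\nmid\infty}g_{F_w}(N)=|\La|>0,
$$
the complex places contributing nothing to $H$. All factors with $w\ne v$ are positive by Corollary~\ref{C.partial}, and therefore so is the factor at $v$.
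\end{proof}

\begin{theorem}\label{T.general}
Let $K$ be a $p$-adic field and $(E,\al)$ a pair over $K$ with solvable kernel $N$. Then
$$
\frac1{|N|}\sum_s\e(s^*\al)=\sum_{\chi\in\Irr_\al(N)^\Ga}\e(b(\chi))\Big(\frac{|N|}{\chi(1)}\Big)_p^d,
$$
where $s$ runs over the sections of $E$.
\end{theorem}
\begin{proof}
By Corollary~\ref{C.reduce} we may assume that the pair is irreducible. If $\om$ is trivial, apply Proposition~\ref{P.isotropic}. Otherwise $g_K(N)>0$ by Propositions~\ref{P.odd}, \ref{P.two} and \ref{P.dyadic}, and Lemma~\ref{L.positive} applies.
\end{proof}

\section{Counting Galois extensions}\label{S.count}

\subsection{The main formulas} It remains to express Theorem~\ref{T.general} for $\al=1$ in terms of algebras.

\begin{proof}[Proof of Theorem~\ref{MainEmb}]
Put $Q=\Gal(L/K)$ and $E=G\times_Q\Ga$, and take $\al=1$. The solutions of the embedding problem are the sections of $E$, so their number is $|N|\,W(E,1)$.

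The center of $L\rtimes G$ consists of the $Q$-invariants in the center of $LN$. It is the \'etale $K$-algebra associated with the $\Ga$-set $\Irr(N)$. So the simple factors with center $K$ correspond to the fixed characters $\chi$. The factor $B$ cut out by the idempotent of $\chi$ has dimension $|Q|\chi(1)^2$ over $L$. Thus $\deg B=|Q|\chi(1)$ and $|G|/\deg B=|N|/\chi(1)$.

The group $\Ga_L$ is a normal subgroup of $E$ with quotient $G$. By Galois descent, the finite dimensional $L\rtimes G$-modules are therefore the same as the semilinear representations of $E$. Let $\beta$ represent $b(\chi)$ and extend $V_\chi$ to a $\beta^{-1}$-representation of $E$. The $B$-modules then correspond to the representations $V_\chi\otimes U$, where $U$ is a $\beta$-representation of $\Ga$. By descent again, these $U$ are the modules over the crossed product algebra of $\beta$. Hence $B$ is Morita equivalent over $K$ to this crossed product, and $\e(B)=\e(b(\chi))$.
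\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Taking $L=K$ in Theorem~\ref{MainEmb} gives \eqref{hom}. M\"obius inversion over the subgroups of $G$ then gives the number of surjections $\Ga_K\ra G$. Each extension with group $G$ accounts for $|\Aut\, G|$ of these, which proves \eqref{ext}.
\end{proof}

\begin{ex}
Let $p=2$ and $G=SL_2(\F_3)$. Put $x=2^d$ and $w=|\mu_3(K)|$, and note that $d$ is even if $w=3$. The set $\Irr_K(G)$ has $w$ characters of degree $1$ and one of degree $3$, all with indicator $1$, and $w$ characters of degree $2$ with indicator $(-1)^d$. The subgroups with $\mu(H,G)\neq0$ are as follows.
$$
\begin{array}{c|c|c|l}
H&\mbox{number}&\mu(H,G)&|\Hom(\Ga_K,H)|\\ \hline
G&1&1&24\big((w+1)x^3+(-1)^dwx^2\big)\\
Q_8&1&-1&8\big(4x^3+(-1)^dx^2\big)\\
C_6&4&-1&12wx\\
C_2&1&4&4x
\end{array}
$$
Since $|\Aut\, G|=24$, the number of $SL_2(\F_3)$-extensions of $K$ is
$$
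\tfrac13(3w-1)\,x\,\big(x^2+(-1)^dx-2\big).
$$
It is zero exactly for $K=\Q_2$, where the absence of such extensions goes back to Weil \cite{We}. In the same way one finds that $K$ has $x(x-1)(x+2)$ extensions with group $GL_2(\F_3)$ if $w=1$, and none if $w=3$.
\end{ex}

\subsection{Dependence on the field and on the group} The right hand side of \eqref{hom} depends on $G$ only through the algebra $KG$. It also retains very little information about $K$.

\begin{cor}\label{C.JR}
Let $K$ and $K'$ be finite extensions of $\Q_p$ with the same degree and the same maximal abelian subextension $K_0$. Then $\Ga_K\cong\Ga_{K'}$.
\end{cor}
\begin{proof}
Character values are cyclotomic, so $\Irr_K(G)=\Irr_{K_0}(G)$, and $\ep_K(\chi)=\ep_{K_0}(\chi)^{[K:K_0]}$. The same holds for $K'$. By \eqref{ext}, the groups $\Ga_K$ and $\Ga_{K'}$ have the same finite quotients. They have finitely many open subgroups of each index, so they are isomorphic \cite[\S16.10]{FJ}.
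\end{proof}

This criterion is due to Jarden and Ritter \cite{JR, Ri}, who assume that $\sqrt{-1}\in K$ when $p=2$; see also \cite{Je}. The proof above makes no distinction between the primes.

\begin{rem}\label{R.McKay}
We do not know whether \eqref{hom} holds for all finite groups. If it does, it contains the McKay conjecture, now a theorem of Cabanes and Sp\"ath \cite{CS}. To see this, let $P$ be a Sylow $p$-subgroup of $G$, and let $d\ra\infty$ through fields containing $\mu_{|G|}$. A homomorphism which maps wild inertia onto a subgroup $R$ is a lift of one of at most $|G|^2$ tame homomorphisms to $N_G(R)/R$. By Theorem~\ref{MainEmb} there are $O(|R|^d)$ such lifts. Separating the homomorphisms for which $R$ is a Sylow subgroup, we obtain
$$
\frac{|\Hom(\Ga_K,G)|}{|G|}=\frac{|\Hom(\Ga_K,N_G(P))|}{|N_G(P)|}+O\big((|P|/p)^d\big).
$$
If \eqref{hom} holds for both groups, comparing the coefficients of $|P|^d$ shows that $G$ and $N_G(P)$ have equally many irreducible characters of degree prime to $p$.
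\end{rem}

\end{document}
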